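# Rigidity and wandering intervals for generalized interval exchanges in every genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the rigidity conjecture of Marmi, Moussa and Yoccoz in every genus. For almost every interval exchange, each $C^{2+\nu}$ generalized interval exchange with zero boundary that is topologically conjugate to it is $C^{1+\alpha}$ conjugate to it. This was known in genus at most two. The main step shows that, for almost every rotation number, every positive Lyapunov exponent of the log-slope vector forces wandering intervals. This was known for the second exponent.

## 1. Introduction

Fix irreducible combinatorial data $\pi$ on $d\ge2$ letters, of genus $g$. For $\lambda$ in the simplex $\Delta$ of length vectors, let $T_\lambda$ be the corresponding interval exchange of $[0,1)$.

A *generalized interval exchange* (GIET) $T$ rearranges intervals $I_1,\dots,I_d$ according to $\pi$, and its branches extend to increasing diffeomorphisms of the closed intervals. Smoothness refers to these extensions. We say $T$ is $C^{1+BV}$ if $\log DT$ has bounded variation on each $I_a$. It is *affine* if $\log DT$ is constant on each $I_a$, and these constants form its *log-slope vector*. The *rotation number* of $T$ is its Rauzy–Veech path. Conjugacies are increasing and respect the labelled partitions.

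The *boundary* $\mathcal B(T)=\partial\log DT$, recalled in §2, is an invariant of $C^1$ conjugacy that generalizes the break sizes of a circle map. Its components sum to $\int D\log DT$.

### Previous results

Marmi, Moussa and Yoccoz [MMY12, §1.2, Problem 2] conjectured a higher-genus version of Herman's theorem [H]: for almost every $\lambda$, a $C^4$ GIET that is topologically conjugate to $T_\lambda$ is $C^1$ conjugate to it. They assume that the map agrees with $T_\lambda$ near the endpoints of the $I_a$ or, more generally, that its conjugacy invariant is trivial. To my knowledge, the best results are the following.

* Ghazouani and Ulcigrai [GU23] proved the conjecture in genus two ($d=4,5$) for $C^3$ maps with $\mathcal B(T)=0$. They improved the conjugacy to $C^{1+\alpha}$ in [GU]. They also reduced genus $g\ge3$ to a problem about Birkhoff sums of piecewise constant functions.
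* Marmi, Moussa and Yoccoz [MMY10] obtained wandering intervals for affine maps with typical rotation number whose log-slope vector has the *second* Lyapunov exponent. The extension to all positive exponents is stated as conjectural in [GU23]. For non-positive exponents there are no wandering intervals; see [TU].
* Berk and Trujillo [BT] proved $C^1$ rigidity for typical $C^3$ maps with equal boundaries and $\int D\log DT=0$, under an additional convergence hypothesis on their renormalizations.
* There are local results in any genus. They describe smooth conjugacy classes near $T_\lambda$: $C^r$ classes with $r\ge2$ in [MMY12], periodic type in [Gh], and bounded type in [GGY2].

### New results

In each theorem the exceptional set of $\lambda$ has Lebesgue measure zero and depends only on $\pi$.

**Theorem 1 (rigidity).** *For almost every $\lambda$ the following holds. Let $T,\tilde T$ be $C^{2+\nu}$ GIETs, $0<\nu\le1$, that are topologically conjugate to $T_\lambda$.*

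*(a) If $\mathcal B(T)=0$, the conjugacy between $T$ and $T_\lambda$ is a $C^{1+\alpha}$ diffeomorphism for some $\alpha>0$.*

*(b) If $\mathcal B(T)=\mathcal B(\tilde T)$ and $\int D\log DT=0$, the conjugacy between $T$ and $\tilde T$ is a $C^1$ diffeomorphism.*

Part (a) proves the conjecture in every genus. It also lowers the smoothness required in genus two.

Let $T_n$ be the induced maps of the accelerated induction defined in §2. Let $\theta_1>\dots>\theta_g>0$ be the positive Lyapunov exponents of its cocycle.

**Theorem 2 (Denjoy alternative).** *For almost every $\lambda$, every $C^{1+BV}$ GIET $T$ with the rotation number of $T_\lambda$ satisfies exactly one of the following.*

*(i) $\|\log DT_n\|_\infty\le e^{o(n)}$, and $T$ is topologically conjugate to $T_\lambda$.*

*(ii) $\|\log DT_n\|_\infty=e^{\theta_in+o(n)}$ for some $2\le i\le g$, and the wandering intervals of $T$ cover a set of full Lebesgue measure.*

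*In particular, an affine map with this rotation number has a wandering interval if and only if its log-slope vector has positive Lyapunov exponent.*

Both theorems rest on an estimate for Birkhoff sums. For a word $X=X_0X_1\cdots$ and $\omega\in\mathbb R^d$, put
$$S^\omega(p)=\sum_{l<p}\omega_{X_l},\qquad 0\le p<|X|.$$
Let $W_n(a)$ be the itinerary of the $a$-th Rokhlin tower of level $n$.

**Theorem 3 (sharp peaks).** *For almost every $\lambda$ the following holds. Let $\omega\in\mathbb R^d$ have exponent $\theta_i$, $2\le i\le g$, and let $0<s<\theta_i/\theta_1$. There is $C$ such that every word $W_n(a)$ has a position $p_*$ with*
$$S^\omega(p)-S^\omega(p_*)\le C-|p-p_*|^s\qquad\text{for all positions }p.$$

### Method

Our argument resembles in part the scheme of Goncharuk, Gorbovickis and Yampolsky [GGY1] for circle maps with small breaks. Once the break sizes are fixed, they view the renormalizations of a map as a pseudo-orbit of a hyperbolic system modelled on isometries. They enrich renormalization with marked points, so that every unstable direction corresponds to topological data. Shadowing then turns a topological conjugacy into exponential convergence.

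In genus $g$ there are $g-1$ unstable directions that the rotation number does not detect. We show that these are also topologically visible. To do so we mark, in each tower, the point where the Birkhoff sum is largest, and follow the marks through the levels.

The new ingredient is the counting argument of §4. A finite piece of the Rauzy path predicts the marks, up to a short list of alternatives. A near tie between two distant marks therefore forces one of a short list of improbable linear relations.

The use of extrema of Birkhoff sums to find wandering intervals comes from [CG, BHM, MMY10]. Shadowing by the linear cocycle for typical rotation numbers is due to [GU23]. We prove the version we need.

## 2. Preliminaries

### The induction

Let $Z_\gamma\in SL(d,\mathbb Z)$ be the matrix of a Rauzy path $\gamma$, acting on piecewise constant functions by Birkhoff summation.

Fix a loop $\gamma_*$ at $\pi$ whose matrix has all entries at least $3$, and such that two occurrences of $\gamma_*$ in a path cannot overlap. To get one, take a loop with entries at least $3$ that begins and ends with bottom arrows, and precede it by a longer loop of top arrows.

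Let $G:\Delta\to\Delta$ run Rauzy–Veech induction until the first occurrence of $\gamma_*$ is completed, and then normalize. Each step of $G$ follows a loop at $\pi$. Let $Z_n$ be the matrix of the step taken at $G^n\lambda$. Its entries are at least $3$, and $\|Z_n\|$ denotes their sum. Put
$$A_n=Z_{n-1}\cdots Z_0,\qquad \chi(v)=\lim\tfrac1n\log|A_nv|,$$
where $|\cdot|$ is the Euclidean norm. Let $\mathcal F_n$ be the σ-algebra generated by the first $n$ loops.

The map $G$ is projectively conjugate to the first return of Rauzy–Veech renormalization to the simplex of $\gamma_*$. We use the following results of Veech, Zorich, Forni and Avila–Viana. See [AV], and [AGY, §4] for return maps of this kind.

**(F1)** $G$ preserves an ergodic probability $\mathbb P$ equivalent to Lebesgue measure, and $\log\|Z_0\|$ is integrable. The $\mathcal F_n$ generate the Borel sets modulo null sets. There is $C_*\ge1$ such that, for all $n$ and all Borel sets $Y$,
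$$C_*^{-1}\mathbb P(Y)\le\mathbb P(G^n\lambda\in Y\mid\mathcal F_n)\le C_*\mathbb P(Y).$$

**(F2)** The matrices of loops at $\pi$ act symplectically on a $2g$-dimensional space $H\subset\mathbb R^d$. This space contains a vector $h$ with positive entries. The exponents on $H$ are $\pm\theta_1,\dots,\pm\theta_g$, and they are distinct and nonzero.

**(F3)** (Twisting [AV, §§4–5].) If $U\subset H$ is isotropic of dimension $k$ and $E\subset H$ has codimension $k$, then $Z_\gamma U\cap E=0$ for some loop $\gamma$ at $\pi$.

By Oseledets' theorem, for almost every $\lambda$ there is a basis $(e_l)$ of $\mathbb R^d$, ordered by decreasing exponent, such that
$$\Big|A_n\sum_l c_le_l\Big|=e^{o(n)}\max_l|c_l|e^{\chi(e_l)n}\quad\text{uniformly in }(c_l).\tag{1}$$
By Birkhoff's theorem, $\|Z_n\|=e^{o(n)}$. For each integrable function $b(Z_0)$ we also have
$$\sum_{m\le j<n}b(Z_j)=(n-m)\,\mathbb E\,b(Z_0)+o(n)\quad\text{uniformly in }0\le m\le n.\tag{2}$$
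Error terms $o(n)$ may depend on $\lambda$ and on fixed data.

### Towers

Let $T$ have the rotation number of $T_\lambda$. After $n$ steps we obtain the first return map $T_n$ to an interval $I^n=\bigsqcup_aI^n_a$, which we do not rescale. The word $W_n(a)$ is the itinerary of $I^n_a$ until its return. The *floors* $T^pI^n_a$, $0\le p<|W_n(a)|$, partition $[0,1)$. The words and the order of the floors depend only on the first $n$ loops.

The word $W_{n+1}(a)$ is a concatenation of words $W_n(b)$, where $b$ occurs $Z_n(a,b)$ times. With $q_n=\min_a|W_n(a)|$, this gives
$$\max_a|W_n(a)|\le q_{n+1}/3,\qquad q_n=e^{\theta_1n+o(n)}.\tag{3}$$
The level-$n$ floors of $T_\lambda$ have lengths between $1/q_{n+2}$ and $1/q_n$.

A *$k$-piece* of an orbit, or of its itinerary, is one complete passage through a tower of level $k$. Cutting an orbit segment into the maximal pieces it contains gives:

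**(D)** A segment of length less than $q_j$ is a disjoint union of pieces of levels $k<j$, with at most $2\|Z_k\|$ pieces of level $k$.

Indeed, its maximal $k$-pieces lie in at most two $(k+1)$-pieces.

There is a continuous nondecreasing semiconjugacy $\Phi$ from $T$ to $T_\lambda$ [MMY12, §2.4]. It maps each closed floor onto the corresponding closed floor. Apart from countably many points, its nontrivial fibres consist of wandering intervals.

### The boundary

Call $\varphi$ *piecewise continuous* if it extends continuously to each $\overline{I_a}$. Write $\operatorname{Var}\varphi$ for the sum of its variations on these intervals. Let $\varphi_n$ be the function on $I^n$ obtained by summing $\varphi$ along the orbit until the first return. We identify vectors with piecewise constant functions, so that this operation sends $\omega$ to $A_n\omega$.

The $2d$ endpoints of the $I_a$ fall into classes, one for each marked point of the suspension surface. The vector $\partial\varphi$ has one component for each class. That component is the sum of the one-sided limits of $\varphi$ over the class, with sign $+$ at right endpoints and $-$ at left endpoints. We use two facts from [MMY12, §3].

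**(F4)** The kernel of $\partial$ on $\mathbb R^d$ is $H$, and $\partial\varphi_n=\partial\varphi$ up to a permutation of the classes. In particular, the exponents on $\mathbb R^d/H$ are zero.

**(F5)** (Gottschalk–Hedlund for interval exchanges.) Suppose $T_\lambda$ has no connection. A piecewise continuous function with uniformly bounded Birkhoff sums equals $u\circ T_\lambda-u$ for some $u\in C^0[0,1]$.

## 3. Transversality

For $1\le k\le g$ let $E^k(\lambda)=\{v\in H:\chi(v)<\theta_k\}$. This space has codimension $k$ in $H$, and $A_nE^k(\lambda)=E^k(G^n\lambda)$. Put
$$\angle(U,E)=\min\{\operatorname{dist}(u,E):u\in U,\ |u|=1\}.$$
This is $1$-Lipschitz in $E$ for the operator-norm distance between orthogonal projections.

The next lemma is a weak analogue of Guivarc'h's regularity theorem for stationary measures.

**Lemma 4.** *Fix $k$, and let $U$ range over the isotropic $k$-planes in $H$.*

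*(a) For each $U$, almost surely $U\cap E^k(\lambda)=0$.*

*(b) There are $\beta,\kappa,C>0$ and sets $Y(U,t)\subset\Delta$, $t\in\mathbb N$, with $\mathbb P(Y(U,t))\le Ce^{-\kappa t}$ and the following property. For almost every $\lambda$, every $\eta>0$, all large $N$, all integers $t\in[\eta N,N]$ and all $U$,*
$$\angle\big(A_jU,E^k(G^j\lambda)\big)\le\beta\ \text{ for all }N\le j<N+t\quad\Longrightarrow\quad G^N\lambda\in Y(A_NU,t).$$

*Proof.* Write $E=E^k$.

(a) The function $p(U)=\mathbb P(U\cap E\ne0)$ is upper semicontinuous on a compact space. Suppose $p(U)=1$. For every loop $\gamma$, the loop $\gamma\gamma_*$ is a concatenation of steps of $G$. Equivariance and (F1) then give $p(Z_{\gamma_*}Z_\gamma U)=1$. If $E_0$ lies in the support of the law of $E$, it follows that $Z_\gamma U\cap Z_{\gamma_*}^{-1}E_0\neq0$ for every $\gamma$. This contradicts (F3).

Hence $\max p<1$. By (F1),
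$$\mathbb P(U\cap E\ne0\mid\mathcal F_n)\le1-C_*^{-1}(1-\max p)$$
for all $n$. The left side converges almost surely to the indicator of the event, so the event is null.

(b) By (a) and compactness, there is $\beta>0$ with $\mathbb P(\angle(U,E)>3\beta)\ge3/4$ for all $U$. Put $c=1/(2C_*)$. Choose $r$ and an $\mathcal F_r$-measurable subspace $E'$ such that the set $Y_0=\{\operatorname{dist}(E,E')>\beta\}$ has measure less than $c/4$. Then $\mathbb P(\angle(U,E')>2\beta)\ge1/2$ for all $U$.

Call $j$ a *success* if $\angle(A_jU,E'(G^j\lambda))>2\beta$. This event is $\mathcal F_{j+r}$-measurable, and its probability given $\mathcal F_j$ is at least $c$. Let $Y(U,t)$ be the event that $[0,t)$ contains fewer than $ct/2$ successes. Azuma's inequality, applied to each residue class modulo $r$, gives $\mathbb P(Y(U,t))\le Ce^{-\kappa t}$ uniformly in $U$.

Under the hypothesis of the implication, each success $j\in[N,N+t)$ satisfies $G^j\lambda\in Y_0$. By Birkhoff's theorem, the number of such $j$ is at most $t\,\mathbb P(Y_0)+o(N)<ct/2$. Thus $G^N\lambda\in Y(A_NU,t)$. ∎

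## 4. Proof of Theorem 3

Fix $2\le i\le g$ and put $\theta=\theta_i$. Fix an isotropic $i$-plane $F\subset H$ containing $h$, independent of $\lambda$.

By Lemma 4(a), almost surely $F\cap E^i=0$. Hence $F\cap E^{i-1}$ is a line, and its nonzero vectors have exponent $\theta$. Until §4.4, $\omega$ denotes either unit vector of this line.

Fix positive integers
$$B\ge\frac2{\theta_{i-1}-\theta},\qquad L\ge\theta_1(B+1)+2,\qquad R\ge\frac L\theta.$$

### 4.1 Blocks

An *$n$-block* is a word $X=W_n(a_1)\cdots W_n(a_l)$ with $1\le l\le3$ and arbitrary letters $a_1,\dots,a_l$. It comes with its decomposition into $j$-pieces for each $j\le n$. There are at most $3d^3$ such blocks. On an $n$-block, for every $v\in\mathbb R^d$,
$$|S^v(p)|\le3|A_nv|+\sum_{k<n}\|Z_k\|\,|A_kv|.\tag{4}$$

A *$v$-peak* of $X$ is a position maximizing $S^v$. The *deficit* of a position $p$ is $\max_XS^\omega-S^\omega(p)$.

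Each $(n-1)$-piece of $X$, together with its immediate neighbours in $X$, forms an $(n-1)$-block. We call this a *child* of $X$. There are at most $3\|Z_{n-1}\|$ children. The *child around $p$* is the one defined by the piece containing $p$. It contains every position of $X$ within distance $q_{n-1}$ of $p$. The *loss* of a child is the least deficit, measured in $X$, of its positions.

For $t>0$ define two sets of levels $n\ge1$.

* $n\in\operatorname{Tie}(t)$ if some $n$-block has two positions at distance at least $q_{n-1}$, both with deficit at most $e^{\theta n-t}$.
* $n\in\operatorname{Gap}(t)$ if some child of some $n$-block has loss in $(e^{\theta n-Lt},e^{\theta n-t}]$.

The set $\operatorname{Tie}(t)$ decreases as $t$ grows.

### 4.2 One close tie forces many others

**Lemma 5.** *There is $\delta>0$ such that the following holds for almost every $\lambda$, every $\eta>0$, all large $n$ and all integers $t\in[\eta n,n/(2R)]$. If $n\in\operatorname{Tie}(Lt)$, then*
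$$\#\big(\operatorname{Tie}(t)\cap\operatorname{Gap}(t)\cap(n-Rt,n]\big)>\delta t.\tag{5}$$

*Proof.* It suffices to treat a fixed rational $\eta$. Put $N=n+Bt$ and $m=n-Rt$. Take $\beta,\kappa,Y$ from Lemma 4 with $k=i-1$.

**Step 1: predicting the peaks.** Let $\omega'$ be a unit vector of $F$ minimizing $|A_N\omega'|$, chosen as a function of $A_N$. Write $\omega'=c\omega+w$ with $w\in F\cap\omega^\perp$. Then
$$|A_Nw|\le2|A_N\omega|=e^{\theta N+o(n)}.$$

The space $F\cap\omega^\perp$ meets $\operatorname{span}(e_i,\dots,e_d)$ trivially. On this space, therefore, (1) holds with the maximum restricted to $l<i$. For $0\le j\le n$ we obtain
$$|A_jw|\le e^{-\theta_{i-1}(N-j)+o(n)}|A_Nw|\le e^{\theta j-2t+o(n)}.$$
Taking $j=0$ shows that $|c|\to1$.

Let $\sigma$ be the sign of $c$, so that $\sigma\omega'/|c|=\omega+w/c$. By (4), for large $n$ we have $|S^{w/c}|\le\frac12e^{\theta j-t}$ on every $j$-block with $j\le n$. Consequently,
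$$\text{every }\sigma\omega'\text{-peak of a }j\text{-block, }j\le n,\text{ has deficit at most }e^{\theta j-t}.\tag{6}$$

**Step 2: a short list.** A *chain* in an $n$-block $X$ is a sequence
$$X^{n-2}\supset X^{n-3}\supset\dots\supset X^m,$$
where $X^{n-2}$ is an $(n-2)$-piece of $X$ and $X^{j-1}$ is a child of $X^j$. Its *endpoint* is the first position of $X^m$, viewed as a position of $X$.

Given a sign $\pm$, the *predicted child* of $X^j$ is the child around its first $\pm\omega'$-peak. A chain is *admissible* for that sign if it takes the predicted child at all but at most $\delta t$ steps.

Consider every sign, every $n$-block, and every pair of admissible chains in it whose endpoints $r<r'$ satisfy $r'-r\ge q_{n-1}/3$. Record the vector $v\in\mathbb Z_{\ge0}^d$ that counts the letters in positions $[r,r')$. Let $\mathcal V$ be the set of recorded vectors. Its definition does not involve $\omega$, and it is $\mathcal F_N$-measurable.

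For any $x\in(0,1)$, the number of admissible chains with a given sign and first term is at most
$$x^{-\delta t}\prod_{m\le j<n}(1+3x\|Z_j\|).$$
To see this, give weight $1$ to each predicted step and weight $x$ to each other step, and sum the weights of all chains.

By dominated convergence we can fix $x$ with $R\,\mathbb E\log(1+3x\|Z_0\|)\le\kappa/10$. Then fix $\delta>0$ with $\delta\log(1/x)\le\kappa/10$. There are $e^{o(n)}$ choices of the sign, the block and the two first terms. By (2), almost surely, for large $n$,
$$\#\mathcal V\le e^{2\kappa t/5+o(n)}\le e^{\kappa t/2}.\tag{7}$$

**Step 3: discarding a null set.** For $v\in\mathcal V$ put $U_v=\{u\in F:\langle u,v\rangle=0\}$. Since $\langle h,v\rangle>0$, this is an isotropic $(i-1)$-plane. Conditioning on $\mathcal F_N$ and using (F1) gives
$$\mathbb P\Big(\#\mathcal V\le e^{\kappa t/2}\text{ and }G^N\lambda\in\bigcup_{v\in\mathcal V}Y(A_NU_v,t)\Big)\le CC_*e^{-\kappa t/2}.$$
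This is summable over the pairs $(n,t)$ with $t\ge\eta n$. By Borel–Cantelli, (7) and Lemma 4(b), almost surely the following holds for large $n$:
$$\text{for each }v\in\mathcal V\text{ there is }j\in[N,N+t)\text{ with }\angle\big(A_jU_v,E^{i-1}(G^j\lambda)\big)>\beta.\tag{8}$$

**Step 4: the contradiction.** Suppose that $n\in\operatorname{Tie}(Lt)$ and that (5) fails. Take a block $X$ and two positions witnessing the tie, and consider the two $(n-2)$-pieces containing them. By (3), every position of one piece is at distance at least $q_{n-1}/3$ from every position of the other.

Build a chain from each of these pieces, using the sign $\sigma$. At level $j$, take the predicted child if its loss is at most $e^{\theta j-Lt}$. Otherwise take a child with loss zero.

Suppose the second case occurs at level $j$. By (6), the predicted child has loss at most $e^{\theta j-t}$, so $j\in\operatorname{Gap}(t)$. That child contains no $\omega$-peak of $X^j$. An $\omega$-peak is therefore at distance at least $q_{j-1}$ from the first $\sigma\omega'$-peak, and (6) gives $j\in\operatorname{Tie}(t)$. Since (5) fails, both chains are admissible.

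Add the losses along each chain and apply (4) to its last term. Each endpoint has deficit in $X$ at most
$$e^{\theta n-Lt}+\sum_{j\le n}e^{\theta j-Lt}+e^{\theta m+o(n)}\le e^{\theta n-Lt+o(n)}.$$
The corresponding $v\in\mathcal V$ thus satisfies
$$|\langle\omega,v\rangle|\le e^{\theta n-Lt+o(n)},\qquad\langle h,v\rangle\ge e^{\theta_1n+o(n)}.$$

Put $u=\omega-\dfrac{\langle\omega,v\rangle}{\langle h,v\rangle}h\in U_v$. For all $N\le j<N+t$,
$$\frac{|A_j(u-\omega)|}{|A_j\omega|}\le e^{(\theta_1-\theta)(j-n)-Lt+o(n)}\le e^{-t},$$
by the choice of $L$. Since $A_j\omega\in E^{i-1}(G^j\lambda)$, this contradicts (8) for large $n$. ∎

### 4.3 Close ties eventually stop

**Proposition 6.** *For almost every $\lambda$ and every $\varepsilon>0$, we have $n\notin\operatorname{Tie}(\varepsilon n)$ for all large $n$.*

*Proof.* Suppose $n\in\operatorname{Tie}(\varepsilon n)$ for arbitrarily large $n$. Fix $K\in\mathbb N$ and put
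$$t_0=\Big\lfloor L^{-K}n\min\Big(\frac\varepsilon L,\frac1{4R}\Big)\Big\rfloor,\qquad t_k=L^kt_0\quad(0\le k\le K).$$
For large $n$, Lemma 5 applies to every level in $(n-Rt_K,n]$ and to every $t_k$.

Since $Lt_K\le\varepsilon n$, the lemma shows that $J=\operatorname{Tie}(t_K)\cap(n-Rt_K,n]$ has more than $\delta t_K$ elements.

Fix $k<K$. Then $J\subset\operatorname{Tie}(Lt_k)$. Some residue class modulo $Rt_k$ contains at least $\#J/(Rt_k)$ elements $j$ of $J$. Their windows $(j-Rt_k,j]$ are disjoint. By Lemma 5, each window contains more than $\delta t_k$ elements of $\operatorname{Gap}(t_k)$. Hence
$$\#\big(\operatorname{Gap}(t_k)\cap(n-2Rt_K,n]\big)\ge\delta^2t_K/R.$$

At level $j$ the losses take at most $9d^3\|Z_{j-1}\|$ values. The intervals $(e^{\theta j-t_{k+1}},e^{\theta j-t_k}]$ are disjoint. So $j$ lies in at most $\min(K,9d^3\|Z_{j-1}\|)$ of the sets $\operatorname{Gap}(t_k)$, $k<K$. Summing over $k$ and using (2),
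$$K\delta^2t_K/R\le2Rt_K\,\mathbb E\min(K,9d^3\|Z_0\|)+o(n).$$
Letting $n\to\infty$ gives
$$\frac{\delta^2}{2R^2}\le\mathbb E\min\Big(1,\frac{9d^3\|Z_0\|}K\Big).$$
The right side tends to $0$ as $K\to\infty$, a contradiction. ∎

### 4.4 Conclusion

Let $p_*$ be an $\omega$-peak of $W_n(a)$ and let $p\ne p_*$. Choose $j$ with $q_{j-1}\le|p-p_*|<q_j$. By (3), $j\le n+1$.

If $j\le n$, the two positions lie in one $j$-piece or in two adjacent ones. These form a $j$-block of which $p_*$ is a peak. If $j=n+1$, we use the $n$-block $W_n(a)$ itself. In both cases Proposition 6 gives
$$S^\omega(p_*)-S^\omega(p)\ge e^{(\theta-\varepsilon)(j-1)}$$
for each $\varepsilon\in(0,\theta)$ and all $j\ge j_0(\varepsilon,\lambda)$.

An arbitrary vector of exponent $\theta$ has the form $c\omega+\omega''$ with $\chi(\omega'')<\theta$. We may take $c>0$ by choosing the sign of $\omega$. By (D),
$$|S^{\omega''}(p)-S^{\omega''}(p_*)|\le2\sum_{k<j}\|Z_k\|\,|A_k\omega''|\le e^{\max(\chi(\omega''),0)\,j+o(j)}.$$
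For small $\varepsilon$ and large $j$, this is negligible compared with $e^{(\theta-\varepsilon)j}$. Since $|p-p_*|=e^{\theta_1j+o(j)}$, Theorem 3 follows. Bounded values of $j$ are absorbed in $C$. ∎

## 5. Shadowing and the proof of Theorem 2

**Lemma 7.** *Put $\tau=\theta_g/2$. For almost every $\lambda$ there are numbers $1\le Q_n\le e^{o(n)}$, and a set $\mathcal G\subset\mathbb N$ of positive density on which $Q_n+\|Z_n\|$ is bounded, with the following property.*

*Let $T$ have the rotation number of $T_\lambda$ and let $0\le s<\tau$. Let $\varphi$ be piecewise continuous with $\operatorname{Var}\varphi_n+|\partial\varphi|=O(e^{-sn})$. Then there is $\omega\in H$ with*
$$\|\varphi_n-A_n\omega\|_\infty=O(Q_ne^{-sn}).$$

*Proof.* Lift $\lambda$ to a typical point of the natural extension of $G$, so that $Z_k$ and $A_k$ are defined for all $k\in\mathbb Z$. Let $P^-_k$ and $P^+_k$ be the stable and unstable Oseledets projections of $H$ at time $k$. Put
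$$\Gamma(n,k)=\begin{cases}A_nA_k^{-1}P_k^-,&k\le n,\\-A_nA_k^{-1}P_k^+,&k>n.\end{cases}$$
By (F2) and the two-sided Oseledets theorem,
$$\|\Gamma(n,k)\|_{\rm op}\|Z_{k-1}\|\le e^{-\theta_g|n-k|+o(|n|+|k|)}.$$
Hence
$$Q_n=1+\sup_{k\in\mathbb Z}e^{\tau|n-k|}\|\Gamma(n,k)\|_{\rm op}\|Z_{k-1}\|$$
is finite, stationary and subexponential. Birkhoff's theorem provides $\mathcal G$.

Take the vector of values of $\varphi_n$ at the left endpoints of the $I^n_a$, and let $\xi_n$ be its orthogonal projection to $H$. By (F4),
$$\|\varphi_n-\xi_n\|_\infty\le C(\operatorname{Var}\varphi_n+|\partial\varphi|)=O(e^{-sn}).$$
So $(\xi_n)$ is a pseudo-orbit of the cocycle: the errors $r_k=\xi_k-Z_{k-1}\xi_{k-1}\in H$ are $O(\|Z_{k-1}\|e^{-sk})$.

Put $\zeta_n=\sum_{k\ge1}\Gamma(n,k)r_k$. Then $|\zeta_n|=O(Q_ne^{-sn})$ and $\zeta_{n+1}-Z_n\zeta_n=r_{n+1}$. Therefore $\xi_n-\zeta_n=A_n\omega$, where $\omega=\xi_0-\zeta_0$. ∎

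Let $T$ be as in Theorem 2. Put $f=\log DT$ and $V=\operatorname{Var}f$, so that $f_n=\log DT_n$. Since the floors are disjoint,
$$\operatorname{Var}f_n\le V,\qquad\operatorname{osc}_{I^n_a}\log DT^p\le V\quad(0\le p\le|W_n(a)|).\tag{9}$$
Lemma 7 with $s=0$ gives $\omega\in H$ with
$$\|f_n-A_n\omega\|_\infty=O(Q_n).\tag{10}$$

We cannot have $\chi(\omega)=\theta_1$. In that case $\omega$ would be a nonzero multiple of $h$ plus a vector of smaller exponent. By (3) and (10), $f_n$ would eventually be everywhere positive or everywhere negative. This is impossible, because $T_n$ is a bijection of $I^n$. By (F2), two cases remain.

### Positive exponent

Suppose $\chi(\omega)=\theta_i$ with $i\ge2$. By (10), $\|f_n\|_\infty=e^{\theta_in+o(n)}$.

By (D) and (10), the sums of $f$ and of $\omega$ along an orbit segment of length $l$ differ by at most $C_\varepsilon l^\varepsilon$, for every $\varepsilon>0$. Theorem 3 and (9) then give $C,s>0$ such that, in every tower,
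$$|T^pI^n_a|\le Ce^{-|p-p_*|^s}\,|T^{p_*}I^n_a|\le Ce^{-|p-p_*|^s}.$$

Given $\eta>0$, there is therefore $r$ such that, for every $n$, at most $d(2r+1)$ floors of level $n$ have total length at least $1-\eta$. The images of these floors under $\Phi$ have lengths tending to zero. Along a subsequence they converge to a finite set, whose $\Phi_*\mathrm{Leb}$-measure is at least $1-\eta$.

Thus $\Phi_*\mathrm{Leb}$ is purely atomic. The nontrivial fibres of $\Phi$ have full measure, which is alternative (ii).

### Negative exponent

Suppose $\chi(\omega)<0$, allowing $\omega=0$. Then
$$\|f_n\|_\infty=O(Q_n).\tag{11}$$
The next lemma gives alternative (i), and so completes the proof of Theorem 2.

Call a probability measure $\mu$ *conformal* if $\mu(TY)=\int_YDT\,d\mu$ for all Borel sets $Y$. Write $k(m,n)=\#(\mathcal G\cap[m,n))$.

**Lemma 8.** *Assume (11).*

*(a) There is $\rho<1$ such that $|J|\le\rho^{k(m,n)}|J'|$ whenever $J\subset J'$ are floors of levels $n\ge m$. In particular, $\Phi$ is a homeomorphism.*

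*(b) For $n\in\mathcal G$, the lengths $|I^n|$ and $|I^{n+1}|$ are uniformly comparable.*

*(c) Lebesgue measure is the only conformal probability measure.*

*Proof.* Let $n\in\mathcal G$. The floors of the $a$-th tower of level $n+1$ that lie in $I^n$ are images of $I^{n+1}_a$ under boundedly many iterates of $T_n$. Since $f_n$ is bounded on $\mathcal G$, every conformal $\mu$ gives these floors comparable masses. The constants do not depend on $n$ or $\mu$.

Each $I^n_b$ contains at least three of these floors, for every $a$. By (9), every floor of level $n+1$ therefore occupies at most a fixed fraction $\rho<1$ of the level-$n$ floor containing it. This proves the inequality in (a). It follows that the mesh of the partitions tends to zero. No fibre of $\Phi$ contains a floor, so $\Phi$ is injective.

The same observation gives
$$\mu(I^n_b)\asymp\sum_a\mu(I^{n+1}_a)=\mu(I^{n+1})$$
for every $b$. With $\mu=\mathrm{Leb}$ this proves (b).

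By (9), it follows that $\mu(J)/|J|\asymp\mu(I^{n+1})/|I^{n+1}|$ for all floors $J$ of level $n\in\mathcal G$. Summing over $J$ shows that these ratios are comparable to $1$. Hence there is $c>0$ such that $\mu\ge c\,\mathrm{Leb}$ for all conformal $\mu$.

Take the largest such $c$. If $c<1$, then $(\mu-c\,\mathrm{Leb})/(1-c)$ is again conformal. This gives $\mu\ge(c+c(1-c))\mathrm{Leb}$ for all conformal $\mu$, a contradiction. So $c=1$, which proves (c). ∎

## 6. Proof of Theorem 1

A map topologically conjugate to $T_\lambda$ has no wandering interval. By §5, both $T$ and $\tilde T$ satisfy (11). We first show that their nonlinearity decays, using the standard coupling argument for transfer operators.

**Lemma 9.** *Suppose $T$ is $C^{2+\nu}$, satisfies (11), and has $\int Df=0$. Then $\operatorname{Var}f_n$ decays exponentially.*

*Proof.* For $m\le n$ and $x\in I^n$, let $r(x)$ be the return time of $x$ to $I^n$ under $T_m$. Put
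$$\mathcal L_{m,n}v(x)=\sum_{0\le l<r(x)}v(T_m^lx)\,DT_m^l(x).$$
These operators are positive and preserve integrals. They satisfy $\mathcal L_{n,n'}\mathcal L_{m,n}=\mathcal L_{m,n'}$ and $Df_n=\mathcal L_{m,n}Df_m$.

Let $\mathcal K_n(K)$ be the cone of positive functions $v$ on $I^n$ such that
$$|\log v(x)-\log v(y)|\le K\big(|x-y|/|I^n_a|\big)^\nu\quad\text{for all }a\text{ and }x,y\in I^n_a.$$

Each branch $T_m^l|_{I^n_a}$ is an iterate $T^p$ with $p<|W_n(a)|$, and it maps into some $I^m_b$. By (9) and Lemma 8(a), on $I^n_a$ we have
$$|D\log DT^p|\le\|Df\|_\infty\sum_{l<p}DT^l\le\frac{e^V\|Df\|_\infty}{|I^n_a|},\qquad\frac{|T^px-T^py|}{|I^m_b|}\le e^V\rho^{k(m,n)}\frac{|x-y|}{|I^n_a|}.$$
So there is a constant $K_0$ with
$$\mathcal L_{m,n}\mathcal K_m(K)\subset\mathcal K_n\big(K_0+K_0\rho^{\nu k(m,n)}K\big).\tag{12}$$

Write $Df=(Df+C)-C$ with $C$ large. By (12), at some $n\in\mathcal G$ we have $Df_n=v^+-v^-$ with $v^\pm\in\mathcal K_n(2K_0)$. The two functions have the same integral $M$, because $\int Df=0$.

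Every return orbit to $I^{n+1}$ visits every $I^n_b$. Since $n\in\mathcal G$, Lemma 8(b) gives
$$\mathcal L_{n,n+1}v^\pm\ge c\sum_b\inf_{I^n_b}v^\pm\ge\frac{c'M}{|I^n|}\ge\frac{2c_1M}{|I^{n+1}|},$$
with positive constants independent of $n$ and $v^\pm$.

Subtract the constant $c_1M/|I^{n+1}|$ from both functions $\mathcal L_{n,n+1}v^\pm$. Their difference is still $Df_{n+1}$, their integrals become $(1-c_1)M$, and their cone constants at most double. By (12), after a fixed number of further elements of $\mathcal G$, their images again have cone constant at most $2K_0$.

We can now repeat the step. Since $\mathcal G$ has positive density, the common integral decays exponentially in $n$. So does $\operatorname{Var}f_n=\|Df_n\|_{L^1}$. ∎

### Part (b)

Let $\psi$ be the conjugacy, with $\psi\circ T=\tilde T\circ\psi$. Put $\tilde f=\log D\tilde T$ and $\varphi=\tilde f\circ\psi-f$. Then
$$\partial\varphi=0,\qquad\varphi_n=\tilde f_n\circ\psi-f_n.$$
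Equality of the boundaries gives $\int D\tilde f=0$. Lemma 9 thus applies to both maps, and $\operatorname{Var}\varphi_n=O(e^{-sn})$ for some $s\in(0,\tau)$.

Lemma 7 provides $\omega\in H$ with $\|\varphi_n-A_n\omega\|_\infty=O(Q_ne^{-sn})$. By (11), $\|\varphi_n\|_\infty\le e^{o(n)}$. Hence $\chi(\omega)\le0$, and then $\chi(\omega)<0$ by (F2). So $\|\varphi_n\|_\infty$ decays exponentially, and so does
$$\epsilon_n=2\sum_{k\ge n}\|Z_k\|\,\|\varphi_k\|_\infty.$$

By (D), all Birkhoff sums of $\varphi$ are bounded by $\epsilon_0$. We apply (F5) through the conjugacy with $T_\lambda$. This gives a continuous $u$ on $[0,1]$ with
$$\varphi=u\circ T-u,\qquad\int e^u\,dx=1.$$

The measure $\mu=e^u\,dx$ satisfies
$$\mu(TY)=\int_Ye^{u\circ T+f}\,dx=\int_Ye^{\tilde f\circ\psi}\,d\mu.$$
Thus $\psi_*\mu$ is conformal for $\tilde T$. By Lemma 8(c) it is Lebesgue measure. Therefore $\psi(x)=\int_0^xe^u$, which is a $C^1$ diffeomorphism.

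### Part (a)

Apply part (b) with $\tilde T=T_\lambda$. It remains to show that $u$ is Hölder continuous.

Now $\varphi=-f$ is Lipschitz on each $I_a$. Since $\psi$ is a diffeomorphism, all level-$n$ floors of $T$ have length $e^{-\theta_1n+o(n)}$.

An orbit segment from $I^n$ back to $I^n$ splits, as in (D), into pieces of level at least $n$. Orbits of $T_n$ are dense in $I^n$, so $\operatorname{osc}_{I^n}u\le\epsilon_n$.

Let $x,y\in I^n_a$ and $p<|W_n(a)|$, and put $m=\lfloor n/2\rfloor$. The first $p$ iterates of $x$ and of $y$ split in the same way into pieces of level at least $m$, followed by fewer than $q_{m+1}$ single steps. The pieces contribute at most $\epsilon_m$ to each Birkhoff sum. At each single step, the two orbits lie in a common floor of level $n$. Hence
$$|u(T^px)-u(T^py)|\le\epsilon_n+2\epsilon_m+Cq_{m+1}e^{-\theta_1n+o(n)}\le C'e^{-cn}$$
for some $c>0$.

An interval shorter than every level-$n$ floor meets at most two of them. Since $u$ is continuous, it follows that $u$ is $\alpha$-Hölder for every $\alpha<\min(1,c/\theta_1)$. Thus $D\psi=e^u$ is positive and Hölder, and $\psi$ is a $C^{1+\alpha}$ diffeomorphism. ∎
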